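\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remar}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\pb}{{\overline{\mathfrak p}}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\GL}{\mathrm{GL}}
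\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Theta congruences and the main conjecture]{Theta congruences and the Iwasawa main conjecture for definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove one divisibility in the anticyclotomic Iwasawa main conjecture for automorphic representations of definite unitary groups in any number $n$ of variables, over an imaginary quadratic field in which the odd prime $p$ splits. At a critical point $s\geq n+1$, the $p$-adic standard $L$-function divides the characteristic series of the Selmer group, up to powers of $p$ and away from a finite set of exceptional characters. That set is empty for stable representations unramified at $p$ and half-integral $s$. Nothing is assumed about ordinarity or the residual Galois representation. The proof shows that zeros of the $p$-adic $L$-function force congruences between theta lifts and other algebraic modular forms on a larger definite unitary group.
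\end{abstract}

\subjclass[2020]{11R23, 11F27, 11F33, 11F67, 11E39}
\keywords{Algebraic modular forms, Hermitian lattices, theta series, congruences, Selmer groups}
\maketitle

\section{Introduction}
Chenevier and Lannes \cite{CL} found numerous congruences between Hecke eigenvectors in the space of functions on the Niemeier lattices. Dummigan and Fretwell \cite{DF} made similar computations for lattices over quadratic fields. In many of these congruences, one eigenvector is a theta lift from a smaller group, with a summand $[d]$ in its global Arthur parameter, and the modulus divides a critical $L$-value. This fits the Bloch--Kato conjecture, since Ribet's construction \cite{Ri} turns a congruence into an element of a Selmer group (cf.\ \cite[\S7.1]{DF}). The general question behind such examples is whether $L$-values always force congruences, and so bound Selmer groups from below. In a $p$-adic family, that bound is one half of Greenberg's main conjecture \cite{Gr}.

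For the standard $L$-function of a unitary group in $n$ variables, this half has been known, as far as we are aware, only for $n\leq 2$. The case $n=1$ is due to Rubin \cite{Ru}, and for CM fields to Hida and Tilouine \cite{HT} and Hsieh \cite{Hs}. For $n=2$, Skinner and Urban \cite{SU} treated signature $(1,1)$, while Wan \cite{W1} and Castella, Liu and Wan \cite{CLW} treated the definite case, all under auxiliary hypotheses. In general rank the $p$-adic $L$-functions have been constructed \cite{EW,EHLS,Ma}. The obstacle has been to show that the relevant Eisenstein series does not vanish modulo the prime in question. Wan \cite{W2} circumvented this at the central point, showing for ordinary forms that a zero gives a Selmer group of positive rank. Takeda \cite{Ta} has obtained congruences on $U(n,n)$ under auxiliary hypotheses. Neither result gives a divisibility.

Harris, Li and Skinner \cite{HLS} proposed using theta lifts and the Rallis inner product formula instead. Cases of low rank are studied by Zhang \cite{Zh} and Lee \cite{Le}, and $p$-adic families of theta lifts by Liu \cite{Liu}. A theta lift from a definite group in two variables also appears in \cite{No}. Here too one must prove that the lift does not vanish.

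We prove the divisibility for definite unitary groups of every rank. Let $E$ be an imaginary quadratic field in which the odd prime $p$ splits. Let $\Pi$ be the base change to $\GL_n(\A_E)$ of an automorphic representation of a definite unitary group, twisted by a Hecke character. Let $s\geq n+1$ be a critical point as in \S\ref{statement}. The values $L(s,\Pi\otimes\nu)$, for anticyclotomic $\nu$ of $p$-power order, are interpolated by a $p$-adic $L$-function $\LL$. If $f_X$ is the characteristic series of the corresponding Selmer group, Theorem \ref{main} says that
$$\ord_\nu\,\LL\ \leq\ \ord_\nu\, f_X$$
at every $p$-adic anticyclotomic character $\nu$ outside an explicit finite set. This set is empty if $\Pi$ is cuspidal and unramified at $p$ and $s\notin\Z$, and then $\LL$ divides $f_X$ once $p$ is inverted. There is no hypothesis on ordinarity, on the level, or on the residual representation.

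The idea is to lift to a definite unitary group in $n+d$ variables, where $d=2s-1$ is large. The lift has parameter $\Pi\nu\oplus[d]$, up to twist, and its norm is $\LL(\nu)$. Two things make a large $d$ useful. First, the large Hermitian space splits into two summands. The first summand absorbs the character $\nu$, and on the second the theta lift is classical and injective, because an Euler product converges. So the family of lifts vanishes at no given $\nu$. Second, although the Galois representation of the lift contains the $d$ characters $\epsilon,\ldots,\epsilon^d$, it is enough to follow the extreme one, $\epsilon$. It splits off only for theta lifts. Soul\'e's theorem prevents it from being linked to the other characters, so in a congruence it must be linked to $\Pi\nu$. That link is the required Selmer class.

We say nothing about the opposite divisibility, nor, in Theorem \ref{main}, about powers of $p$. Corollary \ref{two} extends the result to other values of $s$, including the centre, given a two-variable $p$-adic $L$-function with the standard interpolation property.

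In \S2 we recall what we need about algebraic modular forms, global Arthur parameters and theta lifts, and in \S3 we state the theorem. In \S4 we view theta functions as $p$-adic measures. In \S5 we construct the family of lifts, show that it does not vanish, and compute its norm. In \S6 we identify the eigenforms whose parameter contains $[d]$. The Selmer classes are constructed in \S7, where the proof is completed. \S8 deals with other values of $s$.

\section{Preliminaries}
\subsection{Notation}
Let $E\subset\C$ be an imaginary quadratic field, with quadratic character $\eta$, and let $p$ be an odd prime split in $E$. We fix an isomorphism $\C\simeq\C_p$ and use it without comment. It determines a prime $\pp\mid p$ of $E$. Frobenius elements are geometric, so the cyclotomic character $\epsilon$ corresponds to $|\cdot|$. We give $\epsilon$ Hodge--Tate weight $1$. Let $\psi$ be a non-trivial character of $\A/\Q$, unramified at all finite primes. The coefficient field $k$ is a finite extension of $\Q_p$, enlarged whenever necessary, with ring of integers $\OO$.

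Let $\Gamma\simeq\Z_p$ be the Galois group of the anticyclotomic $\Z_p$-extension of $E$. Put
$$\Lambda=\OO[[\Gamma]]=\OO[[Y]],\qquad \Lambda'=\OO_{\C_p}[[\Gamma]][1/p],$$
and let $\bnu:\Gamma\to\Lambda^\times$ be the tautological character. Elements of $\Lambda'$ are bounded analytic functions of the continuous character $\nu:\Gamma\to\C_p^\times$. They are determined by their values at all but finitely many characters of finite order. Through $z\mapsto z/\overline z$, we also regard $\nu$ as a character of $U(1)(\Q)\backslash U(1)(\A_f)$. It is trivial on compact subgroups of $U(1)(\A_f^p)$.

\subsection{Algebraic modular forms}
Let $W$ be a positive definite Hermitian space of dimension $n$ over $E$, and $G=U(W)$. We identify $G(\Q_p)$ with $\GL(W_\pp)=\GL_n(\Q_p)$. Write $S_\mu$ for the algebraic representation of highest weight $\mu=(\mu_1\geq\dots\geq\mu_n)$. For a compact open subgroup $K_G^p\subset G(\A_f^p)$, put
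$$\XX_G=G(\Q)\backslash G(\A_f)/K_G^p.$$
If $K_G^p$ is small then $\GL_n(\Z_p)$ acts freely on $\XX_G$. The finitely many orbits are the classes in a genus of Hermitian lattices with level structure. If $\pi$ is an automorphic representation of $G(\A)$ with $\pi_\infty=S_\mu$, we identify $\phi_f\otimes v\in\pi_f^{K_G^p}\otimes S_\mu$ with the continuous function $g\mapsto(\phi_f\otimes g_pv)(g)$ from $\XX_G$ to $\C_p$.

\subsection{Global Arthur parameters and Galois representations}
We write $\Pi[d]$ for the isobaric sum of the $\Pi|\cdot|^j$, with $j=\frac{d-1}2,\frac{d-3}2,\ldots,\frac{1-d}2$, and $[d]$ for this sum when $\Pi$ is the trivial character.

\begin{prop}\label{gal}
Let $\pi$ be an irreducible automorphic representation of $G(\A)$ with $\pi_\infty=S_\mu$.
\begin{enumerate}
\item It has a base change $\BC(\pi)=\bigoplus\Pi_i[d_i]$, with each $\Pi_i$ cuspidal and conjugate self-dual. This is compatible with local base change at split primes, and at primes where $E$ and $\pi$ are unramified. Its archimedean parameter is $\bigoplus_i(z/\overline z)^{\mu_i+(n+1)/2-i}$.
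\item Let $\xi$ be a conjugate self-dual Hecke character, and let $\Pi=\BC(\pi)\otimes\xi$ have archimedean parameter $\bigoplus(z/\overline z)^{a_i}$. If all $a_i+s\in\Z$, there is a semisimple $p$-adic Galois representation $r(\Pi,s)$ of $E$ corresponding to $\Pi|\cdot|^s$ at every finite place, up to semisimplification of Weil--Deligne representations. It is de Rham, with Hodge--Tate weights $s+a_i$ at $\pp$ and $s-a_i$ at $\pb$, and $r(\Pi,s)^c\simeq r(\Pi,s)^\vee(2s)$. It is the sum of the representations attached to the $\Pi_i\xi|\cdot|^{s+j}$, and the $\Pi_i$ are tempered at all finite places.
\end{enumerate}
\end{prop}
Part (1) is due to Labesse \cite{La} and Shin \cite{Sh}. For (2) see \cite{CH,Ca} and the references there. In particular, an Euler product $L^S(z,\Pi)$ as above converges absolutely for $\mathrm{Re}\,z>(n+1)/2$.

\subsection{Theta lifts}\label{weil}
Let $\Sigma$ be a finite set of primes, not containing $p$, but containing $2$ and the primes ramified in $E$. Fix a Hecke character $\chi$ of $E$, unramified outside $\Sigma$, with $\chi|_{\A^\times}=\eta$ and $\chi_\infty(z)=|z|/z$. Put $u=\chi_\pp|\cdot|^{1/2}$. Since $\chi|\cdot|^{1/2}$ has infinity type $\overline z$, the number $u(p)$ is a $p$-adic unit.

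Let $\WW$ be a positive definite Hermitian space. Give it the alternating form $\tr_{E/\Q}(\delta\langle\,,\rangle)$, where $\delta^2$ is the discriminant of $E$. The characters $\psi$ and $\chi$ determine a Weil representation $\omega$ of the adelic Heisenberg group and of $U(\WW)(\A)$ \cite{Ku}. It has a theta functional $\Theta$, invariant under rational points. We choose the sign of $\delta$ so that the Fock model is $\omega_\infty=\Sym(\WW\otimes_E\C)$, with its natural action. At $p$, $\omega_p$ is the Schwartz space of $\WW_\pp^\vee$, and
$$\omega(g)f(x)=u(\det g)f(x\circ g).$$
These representations are multiplicative in orthogonal sums.

Take $\WW=\Hom_E(W,V)$, with $V=E^m$ the standard Hermitian space and $m>2n$. Assume that $W$ has a self-dual lattice outside $\Sigma$. There, ``unramified'' refers to the stabilisers of self-dual lattices. The theta lift $\theta(\pi)$ is spanned by the functions $h\mapsto\int_{[G]}\phi(g)\Theta(\omega(g,h)\Phi)\,dg$ on $U(V)(\A)$, for $\phi\in\pi$ and $\Phi\in\omega$. Let $\omega'=\overline\omega$, with theta functional $\Theta'$, and let $B:\omega\otimes\omega'\to\C$ be the invariant pairing.

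\begin{prop}\label{theta}
\begin{enumerate}
\item If non-zero, $\theta(\pi)$ is irreducible, and its local components are the local theta lifts. We then have $\pi_\infty=S_\mu$ with $\mu_n\geq0$, and $\theta(\pi)_\infty=S_{(\mu,0,\ldots,0)}$. At a split prime, $\theta(\pi)$ is a constituent of the representation induced from $\pi\chi^{n-m}\otimes\chi^n$. Outside $\Sigma$, $\theta(\pi)$ is unramified if and only if $\pi$ is, and every spherical Hecke operator of $U(V)$ acts on the unramified vector of $\omega$ as one of $G$ does. Moreover
$$\BC(\theta(\pi))\chi^{-n}=\BC(\pi)\chi^{-m}\oplus[m-n].$$
\item For $\Psi\in\omega\otimes\omega'$ and automorphic forms $\phi,\phi'$ on $G$, the integral of
$$\phi(g)\phi'(g')\,(\Theta\otimes\Theta')\big((\omega(g,h)\otimes\omega'(g',h))\Psi\big)$$
over $g,g',h$ is a fixed non-zero multiple of
$$\int_{G(\A)}B((\omega(g)\otimes1)\Psi)\,\langle g\phi,\phi'\rangle\,dg.$$
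For $\phi\in\pi$ this is an Euler product. Its unramified part is a non-zero constant, independent of $\pi$, times a partial $L$-value of $\BC(\pi)\chi^{-m}$ at $(m-n+1)/2$.
\item Let $\sigma$ be an irreducible space of automorphic forms on $U(V)$. Suppose that $L^S(z,\BC(\sigma)\chi^{-n})$ has its rightmost pole at $z=(m-n+1)/2$. Then $\sigma$ has a non-zero theta lift to $U(W')$, for some Hermitian space $W'$ of dimension $n$.
\end{enumerate}
\end{prop}
Part (1) is Howe duality with the known local descriptions \cite{GT,Mi,MVW}. Part (2) is the Rallis inner product formula in the convergent range \cite{Li2}. Part (3) is a consequence of the regularised Siegel--Weil formula, for which see \cite{JW,Ya}.

\section{The main theorem}\label{statement}
Let $s\in\frac12\Z$, and put
$$d=2s-1,\qquad N=n+d.$$
Let $\pi$ be an irreducible automorphic representation of $G(\A)$, and $\xi$ a unitary Hecke character of $E$ with $\xi|_{\A^\times}=\eta^N$. Then $\Pi=\BC(\pi)\otimes\xi$ has archimedean exponents $a_1>\dots>a_n$ in $s+\Z$. Let $\Sigma$ be as in \S\ref{weil}, with $\pi$ and $\xi$ unramified outside $\Sigma\cup\{p\}$. Let $\GG$ be the Galois group of the maximal extension of $E$ unramified outside $\Sigma\cup\{p\}$. Put $\rho=r(\Pi,s)$, so that $L(\rho,0)=L(s,\Pi)$.

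Choose a stable lattice $T_0$ in $\rho^\vee(1)$. Let $D=T_0\otimes_\OO\Lambda^\vee$, where $\GG$ acts on the Pontryagin dual $\Lambda^\vee$ through $\bnu^{-1}$. Define
$$\Sel(D)=\ker\big(H^1(\GG,D)\to H^1(E_\pp,D)\big),\qquad X=\Sel(D)^\vee.$$
Let $f_X\in\Lambda$ generate the characteristic ideal of $X$, with $f_X=0$ if $X$ is not torsion. When $a_n\geq s>0$, the point $s$ is critical, and the Hodge--Tate weights of $\rho^\vee(1)$ are non-positive at $\pp$ and positive at $\pb$. So this is Greenberg's Selmer group, in the $\Sigma$-imprimitive form used in \cite{SU,W1}.

We call $\nu$ \emph{exceptional} if $\rho\nu$, restricted to the decomposition group $\GG_\pp$, has one of $\epsilon,\ldots,\epsilon^d$ as a constituent. By conjugate duality, the condition at $\pb$ is equivalent.

\begin{thm}\label{main}
Suppose that $a_n\geq s\geq n+1$.
\begin{enumerate}
\item There is a unique $\LL\in\Lambda'$, and it is non-zero, such that for all $\nu$ of finite order
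$$\LL(\nu)=\gamma(s,\Pi_\pp\otimes\nu_\pp,\psi_p)^{-1}\,L^{\Sigma\cup\{p\}}(s,\Pi\otimes\nu).$$
\item For every continuous $\nu:\Gamma\to\C_p^\times$ that is not exceptional,
$$\ord_\nu\,\LL\leq\ord_\nu\,f_X.$$
\item There are only finitely many exceptional $\nu$. There are none if $\rho|_{\GG_\pp}$ has no one-dimensional constituent, or if $\Pi$ is cuspidal, $\Pi_\pp$ is unramified and $s\notin\Z$. When there are none, $\LL$ divides $f_X$ in $\Lambda'$.
\end{enumerate}
\end{thm}
Here $\gamma$ is the Godement--Jacquet factor. The CM periods are absent because they are constants, and so units in $\Lambda'$. The function in (1) is of the kind constructed in \cite{EW,EHLS}, and we shall obtain it along the way. The new assertion is (2).

\begin{proof}[Proof of (3), given (2)]
Suppose $\kappa\nu=\epsilon^j$ on $\GG_\pp$, with $\kappa$ a constituent of $\rho|_{\GG_\pp}$. Since $\GG_\pp$ has open image in $\Gamma$, this leaves finitely many possibilities for $\nu$. Moreover $\nu$ is de Rham at $\pp$. Being anticyclotomic, it therefore comes from a unitary algebraic Hecke character. If $\Pi_\pp$ is unramified and tempered, comparing absolute values of Frobenius eigenvalues gives $s=j\in\Z$. Finally, an element of $\Lambda'$ with finitely many zeros is a polynomial times a unit.
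\end{proof}

Since $\xi\chi^N$ is trivial on $\A^\times$, we may twist $\pi$ and assume from now on that $\xi=\chi^{-N}$. Then $\pi_\infty=S_\mu$ with $\mu_n=a_n-s\geq0$, and $d\geq2n+1$.

\section{Preliminaries on $p$-adic theta functions}
Let $\WW$ be as in \S\ref{weil}, with Riemann form $\mathsf h$ on $\WW\otimes\R$. Let $\Phi_\infty^0$ be the vacuum vector. For $\Phi$ in the finite part of $\omega$, the function
$$\vartheta_\Phi(z)=e^{\pi\mathsf h(z,z)/2}\,\Theta(\omega_\infty(z)\Phi_\infty^0\otimes\Phi)$$
is holomorphic. Elements $\partial\in\Sym(\WW\otimes_E\C)=\omega_\infty$ are differential operators, and $\Theta(\partial\otimes\Phi)=\partial\vartheta_\Phi(0)$. For $w\in\WW$, invariance of $\Theta$ gives
\begin{equation}\label{transl}
\vartheta_\Phi(w+z)=e^{\pi\mathsf h(z,w)+\pi\mathsf h(w,w)/2}\,\vartheta_{\omega_f(-w)\Phi}(z).
\end{equation}

Given $\Omega\in\C^\times$, identify the derivation $\partial_w$ with the linear function $x\mapsto\Omega\,x(w)$ on $\WW_\pp^\vee$. Then $\omega_\infty\otimes\omega_p$ becomes the space of compactly supported, locally polynomial functions on $\WW_\pp^\vee$. Write $\omega^p$ for the part of $\omega$ away from $p\infty$. Part (1) below goes back in substance to \cite{PR,BK}.

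\begin{prop}\label{measure}
For a suitable $\Omega$, independent of $\WW$, the following hold on any lattice $C\subset\WW_\pp^\vee$.
\begin{enumerate}
\item For each $\Phi\in\omega^p$, the functional $f\mapsto\Theta(\Phi\otimes f)$ extends to a bounded $\C_p$-valued measure $\mm_\Phi$ on $C$.
\item Let $\Phi^{\Sigma p}\neq0$ be fixed by a self-dual lattice outside $\Sigma\cup\{p\}$. Every Dirac measure on $C$ is a weak limit of measures $\mm_{\Phi_\Sigma\otimes\Phi^{\Sigma p}}$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose an $\OO_E$-lattice $L\subset\WW$, self-dual at $p$ with $L_\pp^\vee=C$, small enough elsewhere to fix $\Phi$, and with even alternating form. By \eqref{transl}, $\vartheta=\vartheta_{\Phi\otimes\one_C}$ is a section of an ample line bundle $\mathcal B$, rigidified at $0$, on the CM abelian variety $\mathcal A=(\WW\otimes\R)/L$. Every section arises from some $\Phi$ fixed by $L$. Both $\mathcal A$ and $\mathcal B$ extend to $\OO_{\C_p}$, and the reduction is ordinary. Scale $\Phi$ so that $\vartheta$ is integral. Replacing $L$ by $2L$, we may choose an integral section $\vartheta_0$ with $\vartheta_0(0)=1$.

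The torsion of the formal group of $\mathcal A$ is $\WW_\pp/L_\pp$. Identify the formal group with $\Hom(C,\widehat{\mathbb G}_m)$, so that $v\in\WW_\pp/L_\pp$ becomes the character $\zeta_v$ by which $\omega_p(-v)$ multiplies functions on $C$. Integral functions on the formal group are then Fourier transforms of measures on $C$ of norm at most $1$. Under this transform $\partial_w$ becomes multiplication by $\Omega\,x(w)$. By functoriality, $\Omega$ is a universal scalar.

Let $\varpi$ generate a power of $\pp$, with $\overline\varpi\equiv1\pmod\pp$, and let $r$ run through powers of $p$. The rigidified bundles $(\varpi^r)^*\mathcal B$ and $(\overline\varpi^r)^*\mathcal B$ have the same factor of automorphy, so they are isomorphic, also over $\OO_{\C_p}$. Hence
$$f_r(z)=\vartheta(\overline\varpi^rz)/\vartheta_0(\varpi^rz)$$
is a rational function on $\mathcal A$, integral on the formal group. It defines a measure $\mm_r$ of norm at most $1$.

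Let $v\in\pp^{-j}L$. Apply \eqref{transl} to numerator and denominator. The exponential factors cancel, and for large $r$ we get
\begin{equation}\label{fr}
f_r(v+z)=\vartheta_{\Phi\otimes\zeta_v}(\overline\varpi^rz)/\vartheta_0(\varpi^rz).
\end{equation}
Now $\overline\varpi^r\to1$ and $\varpi^r\to0$ in $\C_p$. So the Taylor coefficients of \eqref{fr} converge to those of $\vartheta_{\Phi\otimes\zeta_v}$. Thus $\mm_r(f)\to\Theta(\Phi\otimes f)$ whenever $f$ is a polynomial times some $\zeta_v$. These span the locally polynomial functions, which proves (1).

For (2), take $L$ to be the given self-dual lattice outside $\Sigma\cup\{p\}$, and fix $j$. Putting $z=0$ in \eqref{fr} shows that the image of $\mm_\Phi$ on $C/p^jC$ is given by the restriction of $f_r$ to the finite flat group scheme $\mathcal A[\pp^j]$. Up to an automorphism of this scheme and a unit, that is the restriction of $\vartheta$. Replacing $L$ by $2^aL$ replaces $\mathcal B$ by $\mathcal B^{4^a}$. For large $a$, integral sections surject onto sections over $\mathcal A[\pp^j]$. So there is an $\mm_\Phi$ of norm at most $1$ whose image on $C/p^jC$ is any prescribed Dirac measure. Now let $j\to\infty$.
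\end{proof}

We now let $U(\WW)(\Q_p)$ act on all compactly supported continuous $f$, by the formula in \S\ref{weil}. The functional $\Theta(\Phi\otimes f)=\mm_\Phi(f)$ is still invariant under $U(\WW)(\Q)$. Everything applies to $\omega'$, with $\pp$ and $\pb$ exchanged. It gives measures on $\WW_\pb^\vee=\WW_\pp$, and the action is $\omega'(g)f(y)=u(\det g)^{-1}f(g^{-1}y)$.

\section{A $p$-adic family of theta lifts}
Fix a character $\nu_0$ of $\Gamma$. The auxiliary choices below depend on it. Put
$$V=V_a\oplus V_b=E^n\oplus E^d,\qquad H=U(V),\qquad \WW=\Hom_E(W,V),$$
so $\omega=\omega_a\otimes\omega_b$. At $p$, $\omega$ acts on functions of $x=(x_1\ x_2)\in M_{n\times N}(\Q_p)$, and $\omega'$ on functions of $y=\binom{y_1}{y_2}\in M_{N\times n}(\Q_p)$. The blocks $x_1,y_1$ are square, and
\begin{align*}
\omega(g,h)f(x)&=u(\det g)^{-N}u(\det h)^nf(g^{-1}xh),\\
\omega'(g,h)f(y)&=u(\det g)^{N}u(\det h)^{-n}f(h^{-1}yg).
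\end{align*}
Choose $K_0=1+p^{r_0}M_n(\Z_p)$, with $r_0\geq1$, fixing a non-zero vector in $\pi_p$. Outside $\Sigma\cup\{p\}$ we always use unramified vectors and levels.

\subsection{Choices at $\Sigma$}
Let $\mathcal F$ be the space of functions on $\GL_n(\Z_p)$ spanned by products of $\nu_0^{\pm1}\circ\det$, a matrix coefficient of $S_\mu$ or $S_\mu^\vee$, and a function on $\GL_n(\Z_p)/K_0$. It is finite-dimensional and stable under translations. For $\Phi_a\in\omega_{a,\Sigma}$ and $g\in G(\A_f)$, let $\mm^a_g$ be the measure $f\mapsto\Theta(\omega_a(g)(\Phi_a\otimes f))$. Define $\mm'^a_g$ likewise, using $\overline{\Phi}_a$.

\begin{lem}\label{good}
There is a $\Phi_a$ such that, for all $g$, the endomorphisms of $\mathcal F$ sending $f$ to
$$a\mapsto\int_{\GL_n(\Z_p)}f(x_1a)\,d\mm_g^a(x_1),\qquad a\mapsto\int_{\GL_n(\Z_p)}f(y_1^{-1}a)\,d\mm'^a_g(y_1)$$
are invertible.
\end{lem}
\begin{proof}
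For a given $g$, each condition holds for some $\Phi_a$, since by Proposition \ref{measure}(2) the measure can approximate the Dirac measure at the identity. For a given $\Phi_a$, the conditions are unaffected by left translation of $g$ by $G(\Q)$, or right translation by a compact open subgroup. By compactness, some finite-dimensional subspace of $\omega_{a,\Sigma}$ contains a solution of each condition for each $g$. On that subspace there are only finitely many conditions. Each is the non-vanishing of a non-zero polynomial in $\Phi_a$ or in $\overline\Phi_a$, so a general element satisfies them all.
\end{proof}

The next lemma uses the stable range, in the manner of Li \cite{Li1}. Write $\Q_\Sigma=\prod_{\ell\in\Sigma}\Q_\ell$.

\begin{lem}\label{proj}
There are an arbitrarily small compact open subgroup $K_{G,\Sigma}$ fixing $\Phi_a$, a non-zero $\Phi_b\in\omega_{b,\Sigma}$ fixed by it, and $e\in C_c^\infty(H(\Q_\Sigma))$, such that
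\begin{enumerate}
\item $\omega_b(g)\Phi_b$ is orthogonal to $\Phi_b$ for $g\notin K_{G,\Sigma}$;
\item $e$ acts on $\omega_\Sigma$ as the orthogonal projection onto the span of the $G(\Q_\Sigma)$-translates of $\Phi=\Phi_a\otimes\Phi_b$;
\item $e$ kills the Weil representation for $(W',V)$ if $\dim W'=n$ and $W'_\Sigma\not\simeq W_\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $d\geq2n+1$, $V_{b,\Sigma}$ is the sum of $n$ hyperbolic planes and a space $V_c$. Let $\omega_1$ be the Weil representation for $(W,V_a\oplus V_c)$. Put $\Phi_1=\Phi_a\otimes\Phi_c$, with any $\Phi_c\neq0$.

In the mixed model, $\omega_\Sigma$ consists of Schwartz functions $W_\Sigma^n\to\omega_1$. Consider the parabolic subgroup of $H$ stabilising a maximal isotropic subspace of the hyperbolic planes. Its Levi factor $\GL_n(E\otimes\Q_\Sigma)$ acts on $W_\Sigma^n$ by right translation, up to a character. The centre of its unipotent radical $U$ acts at $x$ by the character attached to the Gram matrix of $x$. If $x$ is a basis, $U$ acts on the value at $x$ through the whole Heisenberg group, so irreducibly.

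Fix a basis $x_0$. Choose $f\in C_c^\infty(U)$ acting at $x_0$ as the orthogonal projection onto $\C\Phi_1$. Let $J$ be a compact open subgroup of the Levi factor, so small that $f$ is invariant under conjugation by $J$. Put $K_{G,\Sigma}=\{g:gx_0\in x_0J\}$. Shrinking $J$, we may assume that $K_{G,\Sigma}$ fixes $\Phi_a$ and $\Phi_c$, and that the characters in the model are trivial on both groups. Put $\Phi_b=\one_{x_0J}\otimes\Phi_c$. Then (1) holds, because the supports are disjoint.

The Gram matrices of elements of $x_0J$ form a compact open set. By Fourier inversion, some function $f'$ on the centre of $U$ acts as multiplication by the characteristic function of its inverse image. For $W$ that inverse image is $G(\Q_\Sigma)x_0J$, and for $W'$ as in (3) it is empty. The composite of $f$, $f'$ and averaging over $J$ therefore satisfies (2) and (3). To obtain $e$, convolve it with the idempotent of a compact open subgroup of $H(\Q_\Sigma)$ fixing $\Phi$.
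\end{proof}

Take $K_{G,\Sigma}$ so small that it fixes a non-zero vector of $\pi_\Sigma$ and $\GL_n(\Z_p)$ acts freely on $\XX_G$. Take $K_{H,\Sigma}$ so small that it fixes $\Phi$, $e$ is bi-invariant under it, and $\GL_N(\Z_p)$ acts freely on $\XX_H$. Define measures
$$\mm_{g,h}(f)=\Theta(\omega(g,h)(\Phi\otimes f)),\qquad\mm'_{g,h}(f)=\Theta'(\omega'(g,h)(\overline\Phi\otimes f)).$$

\subsection{Ordinary families}
Let $\VV$ be the space of $\phi:\XX_G\to S_\mu^\vee(\C_p)$ with $\phi(ga)=a^{-1}\phi(g)$ for $a\in K_0$. It is the sum of the spaces $(\pi'_f)^{K_G^pK_0}$, over the automorphic $\pi'$ with $\pi'_\infty=S_\mu$, counted with multiplicity. Let $\VV'$ be the analogous space with values in $S_\mu$, which is dual to $\VV$. Fix a non-zero $\phi'\in\VV'$ belonging to $\pi^\vee$.

Let $Q\subset\GL_N(\Z_p)$ be the subgroup fixing the first $n$ basis vectors. Let $\MM$ be the module of continuous functions $F:\XX_H/Q\to S_\mu^\vee(\OO)\otimes\Lambda$ such that
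$$F(h\,\diag(a,1_d))=\bnu(\det a)\,a^{-1}F(h)\qquad(a\in K_0).$$
It carries commuting Hecke operators $T_i=[Q\,\diag(1_{N-i},p^{-1}1_i)\,Q]$, for $1\leq i\leq d$.

Let $M$ be the image of the ordinary projector $\lim_j(T_1\cdots T_d)^{j!}$. By Hida's theory (see \cite{Hi}, and \cite[\S2]{Ge}, \cite{BD} for definite unitary groups), $M$ is free of finite rank over $\Lambda$. For $\nu$ of finite order,
\begin{equation}\label{control}
M_\nu:=M\otimes_{\Lambda,\nu}\C_p=\bigoplus_\sigma(\sigma_f^p)^{K_H^p}\otimes\Hom_{K_0}(\nu\circ\det,\sigma_p^Q)^{\mathrm{ord}},
\end{equation}
where $\sigma$ runs over automorphic representations with $\sigma_\infty=S_{(\mu,0^d)}$, with multiplicity.

We recall the reason. Elements of $\MM$ are forms of finite level at $p$ whose values are continuous functions on a neighbourhood of $0$ in the opposite unipotent radical $M_{d\times n}$. The operator $T_d$ contracts this neighbourhood. So, modulo the maximal ideal, it is locally nilpotent on functions vanishing at $0$. This gives the finiteness. It also shows that nothing ordinary survives in the quotient by the algebraic representation, which gives \eqref{control}.

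\subsection{The lift and its transpose}
For $\phi\in\VV$, put $\phi_\bnu=\phi\cdot(\bnu\circ\det)$ and
$$\theta(\phi)(h)=\sum_{g\in\XX_G/\GL_n(\Z_p)}\ \int_{x\in M_{n\times N}(\Z_p),\ x_1\in\GL_n(\Z_p)}\phi_\bnu(gx_1)\,d\mm_{g,h}(x).$$
The terms do not depend on the representatives $g$, and $\theta(\phi)$ is a function of the type defining $\MM$, with coefficients in $\Lambda'$.

For $F\in\MM$, define $F_h$ on $M_{N\times n}(\Q_p)$ as follows. If $y$ consists of the first $n$ columns of some $c\in\GL_N(\Z_p)$, in which case we call $y$ primitive, put $F_h(y)=F(hc)$. Otherwise put $F_h(y)=0$. Define
$$\theta^*(F)=\sum_{g\in\XX_G/K_0}\ \sum_{h\in\XX_H/\GL_N(\Z_p)}\bnu(\det g)^{-1}\int\langle\phi'(g),F_h(y)\rangle\,d\mm'_{g,h}(y)\ \in\Lambda'.$$

At $\nu$ of finite order, $\theta(\phi)$ is a classical theta lift of $\phi_\nu$, since the integrand is locally polynomial. By Proposition \ref{theta}(1), $\theta^*$ is an eigenvector for the Hecke operators at split primes outside $\Sigma\cup\{p\}$. So is $\theta(\phi)$, when $\phi$ lies in a single $\pi'$. By Lemma \ref{proj}(2),
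\begin{equation}\label{efix}
e\,\theta(\phi)=\theta(\phi),\qquad\theta^*\circ e=\theta^*.
\end{equation}

\begin{lem}\label{eigen}
Both $\theta(\phi)$ and $\theta^*$ are eigenvectors for $T_i$, with the unit eigenvalue $u(p)^{-ni}\binom di_p$, where $\binom di_p$ is the Gaussian binomial coefficient. Hence $\theta(\phi)\in M\otimes_\Lambda\Lambda'$, and $\theta^*$ factors through the ordinary projector.
\end{lem}
\begin{proof}
Think of a point of $\GL_N(\Q_p)/Q$ as a lattice $L$ with a primitive $n$-tuple $y$. Then $T_i$ sums over the $L'\supset L$ with $L'/L\simeq\mathbb F_p^i$ in which $y$ stays primitive. The character in the Weil representation contributes $u(p)^{-ni}$.

In $\theta(\phi)$ we integrate over $x:L\to\Z_p^n$ with $xy$ invertible. For such an $x$ we have $L=\langle y\rangle\oplus\ker x$, and exactly $\binom di_p$ of the $L'$ satisfy $x(L')\subset\Z_p^n$.

In $\theta^*(T_iF)$ we exchange the sums over $L$ and $L'$. Given $L'$ and a primitive $y$ in it, exactly $\binom di_p$ of the $L$ contain $y$.
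\end{proof}

\begin{prop}\label{nonvan}
At $\nu_0$, the map $\theta:\VV\to M_{\nu_0}$ is injective, and the functional $\theta^*$ on $M_{\nu_0}$ is non-zero.
\end{prop}
\begin{proof}
Let $\phi\neq0$. Take $h=(a,h_b)$, with $a\in\GL_n(\Z_p)\subset U(V_a)(\Q_p)$ and $h_b\in U(V_b)(\A_f)$. At $\nu_0$ the value $\theta(\phi)(h)$ is
$$\sum_g\phi^\sharp_a(g)\,\Theta(\omega_b(g,h_b)\Phi_b^0),\qquad\phi^\sharp_a(g)=\int_{\GL_n(\Z_p)}\phi_{\nu_0}(gx_1a)\,d\mm_g^a(x_1).$$
Here $\Phi_b^0$ is $\Phi_b$ at $\Sigma$, the vacuum at infinity, and unramified elsewhere, including at $p$. The coordinates of $x_1\mapsto\phi_{\nu_0}(gx_1)$ lie in $\mathcal F$. So $\phi_a^\sharp\neq0$ for some $a$, by Lemma \ref{good}.

Each coordinate of $\phi_a^\sharp$ is a function on the finite set $\XX_G/\GL_n(\Z_p)$. Through $\C_p\simeq\C$ it is a classical scalar-valued form, and the sum above is its classical theta lift to $U(V_b)$. Apply Proposition \ref{theta}(2) with $m=d$, and Lemma \ref{proj}(1). Different $\pi'$ have orthogonal lifts, and on each $\pi'$ the lift multiplies square norms by a non-zero constant times
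$$L^\Sigma\big(\tfrac{d-n+1}2,\BC(\pi')\chi^{-d}\big).$$
This is an absolutely convergent Euler product, since $d>2n$, and so it is non-zero. Hence $\theta(\phi)\neq0$ at $\nu_0$.

For $\theta^*$, take $h\in H(\A_f)$ and $v\in S_\mu^\vee(\OO)$. Let $F\in\MM$ be supported on the orbit of $h$, with $F_h(y)=\one_{K_0}(y_1)\bnu(\det y_1)\,y_1^{-1}v$ for integral $y$. Then
$$\theta^*(F)=\sum_{g\in\XX_G/\GL_n(\Z_p)}\ \int_{y\in M_{N\times n}(\Z_p),\ y_1\in\GL_n(\Z_p)}\langle\phi'_{\bnu^{-1}}(gy_1^{-1}),v\rangle\,d\mm'_{g,h}(y).$$
This is the analogue of $\theta(\phi)(h)$ for $\omega'$. By the same argument it is non-zero at $\nu_0$ for some $h$ and $v$. By Lemma \ref{eigen} we may replace $F$ by its ordinary projection.
\end{proof}

\begin{prop}\label{norm}
Theorem \ref{main}(1) holds. There is a constant $c\neq0$ such that
$$\theta^*(\theta(\phi))=c\,\LL\cdot\langle\phi,\phi'\rangle\qquad\text{for all }\phi\in\VV.$$
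\end{prop}
\begin{proof}
From the definitions,
$$\theta^*(\theta(\phi))=\sum_{g,g',h}\iint\langle\phi'_{\bnu^{-1}}(g'),\phi_\bnu(g\,xy)\rangle\,d\mm_{g,h}(x)\,d\mm'_{g',h}(y),$$
the integral being over integral $x,y$ with $xy\in\GL_n(\Z_p)$. Specialise at $\nu$ of finite order. The integrand is then locally polynomial, so Proposition \ref{theta}(2) applies. The result is zero on components of $\VV$ not isomorphic to $\pi$. For $\pi$ it is a product of local integrals, which we now compute. All constants below are non-zero and independent of $\nu$.

The unramified places give a constant times $L^{\Sigma\cup\{p\}}(s,\Pi\otimes\nu)$. By Lemma \ref{proj}(1), the integral at $\Sigma$ is a constant times the local pairing of $\phi$ and $\phi'$. At infinity the vector is the polynomial $S_\mu(xy)$. This is the canonical $H$-invariant tensor in the product of the component $S_\mu^\vee\boxtimes S_{(\mu,0^d)}$ of $\omega_\infty$ with the dual component of $\omega'_\infty$. As $B$ pairs these components perfectly, we again get a constant times the local pairing.

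At $p$, the pairing $B$ is integration against $\psi_p(\pm\tr\,xy)$. The image of Haar measure under $(x,y)\mapsto z=xy$, restricted to $\GL_n(\Z_p)$, is a Haar measure. Let $\varphi$ be the matrix coefficient of $\Pi_\pp\otimes\nu_\pp$ defined by $\phi$ and $\phi'$. The local integral is a constant times
$$\int_{\GL_n(\Q_p)}|\det g|^{N/2}\int_{\GL_n(\Z_p)}\varphi(gz)\,\psi_p(\pm\tr\,gz)\,dz\,dg.$$
For large $r$, $\varphi$ is right invariant under $1+p^rM_n(\Z_p)$. Averaging $z$ over this group, and noting that $N/2=s+(n-1)/2$, we get a constant times
$$\int_{\GL_n(\Q_p)\cap p^{-r}M_n(\Z_p)}\varphi(g)\,\psi_p(\pm\tr\,g)\,|\det g|^{s+(n-1)/2}\,dg.$$
This is a convergent Godement--Jacquet integral. The Fourier transform of its Schwartz function is the probability measure on $\pm1+p^rM_n(\Z_p)$. By the local functional equation \cite{GJ}, and since $\nu(-1)=1$, it equals a constant times $\gamma(s,\Pi_\pp\otimes\nu_\pp,\psi_p)^{-1}\varphi(1)$.

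This proves the formula at every $\nu$ of finite order. Choosing $\phi$ with $\langle\phi,\phi'\rangle\neq0$ defines $\LL\in\Lambda'$. It is non-zero because the Euler product converges, and the $\gamma$-factor is an $\varepsilon$-factor for very ramified $\nu$.
\end{proof}

\section{Eigenforms whose parameter contains $[d]$}
For $\sigma$ in \eqref{control}, put $R_\sigma=r(\BC(\sigma)\chi^{-n},s)$. Its Hodge--Tate weights at $\pp$ are $1,\ldots,d$, together with the $a_i+s\geq d+1$. For the lift of $\pi\otimes\nu$ we have
$$R_\sigma=\rho\nu\oplus\epsilon\oplus\epsilon^2\oplus\dots\oplus\epsilon^d.$$
Call $\nu$ \emph{deep} if it has finite order and conductor greater than $p^{r_0}$ at $\pp$. Almost all characters of finite order are deep.

\begin{lem}\label{local}
Let $\nu$ be deep, and let $\sigma$ contribute to $M_\nu$.
\begin{enumerate}
\item $\sigma_p$ is irreducibly induced from a representation $\sigma_1\otimes\sigma_2$ of $\GL_n\times\GL_d$, where $\sigma_2$ is unramified and the cuspidal support of $\sigma_1$ contains no unramified character. The factor at $p$ in \eqref{control} is $\Hom_{K_0}(\nu\circ\det,\sigma_1)$, and the $T_i$ act on it by scalars.
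\item There is a $\GG_\pp$-stable flag $R_\sigma=R^0\supset R^1\supset\dots\supset R^d$, with $R^{j-1}/R^j=\epsilon^j\,\mathrm{unr}(b_j)$ for units $b_j$. If $e_i$ is the $i$th elementary symmetric function, then
\begin{equation}\label{satake}
T_i=u(p)^{-ni}\,p^{-i(i+1)/2}\,e_i(p\,b_1^{-1},\ldots,p^db_d^{-1}).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
By the theory of canonical liftings, the part of $\sigma_p^Q$ on which $T_d$ is invertible is identified with the $\GL_d(\Z_p)$-invariants in the Jacquet module for $\GL_n\times\GL_d$. So the normalised Jacquet module has a constituent $\sigma_1\otimes\sigma_2$, with $\sigma_2$ unramified and $\sigma_1\nu^{-1}$ having a $K_0$-fixed vector. A character in the cuspidal support of $\sigma_1\nu^{-1}$ has conductor at most $p^{r_0}$. Hence the support of $\sigma_1$ has no unramified character. The induced representation is therefore irreducible \cite{Ze}. By the geometric lemma, $\sigma_1\otimes\sigma_2$ is the only constituent of the Jacquet module with $\GL_d(\Z_p)$-invariants, and it occurs once. This gives (1).

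The operator $T_i$ acts as $p^{ni/2}$ times the standard operator of $\diag(1,p^{-1}1_i)$ on $\sigma_2$. Write the Satake parameters of $\sigma_2\chi^{-n}|\cdot|^s$ as $p^{-j}b_j$. Then the Satake isomorphism gives \eqref{satake}. As all $T_i$ are units, we can order the parameters so that all $b_j$ are units.

Thus $-1,\ldots,-d$ occur among the slopes of $D_{\mathrm{pst}}(R_\sigma|_{\GG_\pp})$. They are also the $d$ largest jumps of the Hodge filtration, the others being at most $-d-1$. By weak admissibility, the sum of the $i$ largest slopes is at most the sum of the $i$ largest jumps. Inductively, $-1,\ldots,-d$ are the $d$ largest slopes, each occurring once. So for $j\leq d$ the part of slope less than $-j$ is a weakly admissible subobject. These subobjects give the flag.
\end{proof}

Let $\TT\subset\mathrm{End}_\Lambda(M)$ be generated by the $T_i$ and the spherical Hecke operators at split primes outside $\Sigma\cup\{p\}$. It is finite and torsion-free over $\Lambda$. It acts semisimply on $M_\nu$ for deep $\nu$, so it is reduced. By Chebotarev's theorem, the traces of the $R_\sigma$ interpolate to a continuous pseudocharacter $\tau:\GG\to\TT$. By \eqref{satake} and Hensel's lemma, the $b_j$ interpolate to units of $\TT$. Put $\kappa_j=\epsilon^j\,\mathrm{unr}(b_j):\GG_\pp\to\TT^\times$.

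For a minimal prime $\qq$ of $\TT$, let $R_\qq$ be the semisimple representation with trace $\tau$, over an algebraic closure of $\mathrm{Frac}(\TT/\qq)$. It spreads out, over a finite cover of a dense open subset of the component, to a family with semisimple fibres. Deep points are dense, and the existence of a stable flag with given characters is a closed condition. Using conjugate duality at $\pb$, we obtain the following.
\begin{itemize}
\item[$(\pp)$] $R_\qq|_{\GG_\pp}$ has a $d$-dimensional quotient whose graded pieces, from the top, are $\kappa_1,\ldots,\kappa_d$.
\item[$(\pb)$] $R_\qq|_{\GG_\pb}$ has a $d$-dimensional subrepresentation whose graded pieces, from the top, are $\kappa'_1,\ldots,\kappa'_d$, where $\kappa'_j=\epsilon^{d+1}(\kappa_{d+1-j}^c)^{-1}$.
\end{itemize}

The lift of $\pi$ is non-zero by Proposition \ref{nonvan}. It defines a $\Lambda$-algebra homomorphism $\lambda:\TT\to\Lambda$ with
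$$\lambda\circ\tau=\bnu\,\tr\rho+\epsilon+\dots+\epsilon^d,\qquad\lambda\circ\kappa_j=\epsilon^j,\qquad\lambda\circ\kappa'_j=\epsilon^j.$$
Since $\theta^*\circ\theta\neq0$, the eigenvalues of $\theta^*$ are also given by $\lambda$.

Let $\mathfrak a$ be the intersection of those $\qq$ for which $\epsilon$ is a constituent of $R_\qq$. Let $M^\theta\subset M$ be the submodule killed by $\mathfrak a$. It is saturated, and $\theta(\VV)\subset M^\theta\otimes\Lambda'$.

\begin{prop}\label{rank}
The module $e(M^\theta\otimes\Lambda')$ has rank at most $\dim\VV$.
\end{prop}
\begin{proof}
It suffices to bound $\dim eM^\theta_\nu$ for deep $\nu$. If $\sigma$ contributes to $M^\theta_\nu$, then $\epsilon$ is a constituent of $R_\sigma$.

Write $\BC(\sigma)\chi^{-n}=\bigoplus\Pi_i[d_i]$. By temperedness, $\epsilon$ comes from a term $\Pi_i|\cdot|^{s+j}$ with $s+j=1$, so $d_i\geq d$. As $N<2d$, $\Pi_i$ is a character, and then it is trivial. If $d_i>d$ then $0$ would be a Hodge--Tate weight at $\pp$. Hence
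$$\BC(\sigma)\chi^{-n}=\Pi'\oplus[d],$$
with $\Pi'$ of rank $n$. The Euler product of $\Pi'$ converges for $\mathrm{Re}\,z\geq s$, so the partial $L$-function of $\sigma$ has its rightmost pole at $s=(N-n+1)/2$. By Proposition \ref{theta}(3), every automorphic realisation of $\sigma$ has a non-zero lift to some $U(W')$ with $\dim W'=n$.

Suppose that $W'$ has signature $(n-q,q)$. The highest weights of $H(\R)$ in its Fock model, after adding $q$ to every entry, have at most $n-q$ positive entries. The weight $(\mu,0^d)$ therefore forces $q=0$. So no realisation of $\sigma$ is orthogonal to all theta lifts from positive definite spaces $W'$. It follows that these lifts span the whole $\sigma$-isotypic space.

At an inert $\ell\notin\Sigma$, the unramified representation $\sigma_\ell$ occurs in dimension at most $N+1$ in the tower of spaces with a self-dual lattice. By the conservation relation \cite{SZ}, it does not occur in dimension $n$ in the other tower. So $W'_\ell\simeq W_\ell$. By Lemma \ref{proj}(3) and the Hasse principle, $e$ kills the contribution of every $W'\not\simeq W$.

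It remains to bound the contribution of $\sigma=\theta(\pi')$, for $\pi'$ on $G$. Necessarily $\pi'_\infty=S_\mu$, and $\pi'$ is unramified outside $\Sigma\cup\{p\}$. By Lemma \ref{proj}(2), $e\sigma_\Sigma$ is spanned by the image of $\Phi\otimes(\pi'_\Sigma)^{K_{G,\Sigma}}$.

At $p$, $\sigma_p$ is a constituent of the representation induced from $\pi'_p\chi^{-d}\otimes\chi^n$. By Lemma \ref{local}(1) its cuspidal support has exactly $d$ unramified characters, so that of $\pi'_p$ has none. Hence $\sigma_1=\pi'_p\chi^{-d}$. The contribution of $\theta(\pi')$ therefore has dimension at most that of $(\pi'_f\otimes\nu^{-1})^{K_G^pK_0}$. Summing over $\pi'$ gives $\dim\VV$.
\end{proof}

\section{Congruences and Selmer groups}
Let $y_0$ be the value of $Y$ at $\nu_0$, and put $A'=\C_p[[Y-y_0]]$. The next proposition is a form of Ribet's construction. It uses the generalised matrix algebras of Bella\"iche and Chenevier \cite{BC}, and a variant of the Fitting ideal argument of Mazur and Wiles \cite{MW}.

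\begin{prop}\label{ribet}
Suppose that $\nu_0$ is not exceptional and that $f_X\neq0$. Then there is $t\in\TT\otimes_\Lambda A'$ with $t\mathfrak a=0$ and $\ord_{\nu_0}\lambda(t)\leq\ord_{\nu_0}f_X$.
\end{prop}
\begin{proof}
If $y_0$ is transcendental over $\Q_p$, no non-zero element of $\Lambda$ vanishes at $\nu_0$. We may then take any $t\in\TT$ that lies in every minimal prime except $\ker\lambda$, and not in $\ker\lambda$.

So assume $y_0\in k$. Put $A=k[[Y-y_0]]$ and $\varpi=Y-y_0$. Let $\widehat\TT$ be the local factor of $\TT\otimes_\Lambda A$ through which $\lambda$ factors. It is reduced, and finite flat over $A$. Put $I=\ker(\lambda:\widehat\TT\to A)$.

\emph{Step 1: the matrix algebra.} Modulo $I$, $\tau$ is the sum of the traces of representations $\rho_j$ over $A$. These are $\rho_j=\epsilon^j$ for $1\leq j\leq d$, and the twists by $\bnu$ of the absolutely irreducible constituents of $\rho$ for $j>d$. Their reductions are pairwise non-isomorphic, because $\rho$ has distinct Hodge--Tate weights and $\nu_0$ is not exceptional.

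By \cite[Theorem 1.4.4, Proposition 1.5.1]{BC}, $\RR=\widehat\TT[\GG]/\ker\tau$ is an algebra of block matrices. The entries of the $(i,j)$ block lie in a finitely generated submodule $B_{ij}$ of $\mathrm{Frac}\,\widehat\TT$, and
$$B_{ii}=\widehat\TT,\qquad B_{ij}B_{jl}\subset B_{il},\qquad B_{ij}B_{ji}\subset I\quad(i\neq j).$$
It acts faithfully on the sum of the $R_\qq$, over the minimal primes $\qq$ of $\widehat\TT$. For $j\neq1$, put
$$N_j=B_{1j}\Big/\Big(IB_{1j}+\sum_{l\neq1,j}B_{1l}B_{lj}\Big).$$
By \cite[Theorem 1.5.5, Proposition 1.5.10]{BC}, for each $a\geq1$ there is an injection
\begin{equation}\label{ext}
\Hom_A(N_j,A/\varpi^a)\hookrightarrow H^1\big(\GG,\Hom(\rho_j,\epsilon)\otimes A/\varpi^a\big).
\end{equation}
The extensions $0\to\epsilon\to\mathcal E\to\rho_j\to0$ in its image are $\RR$-modules.

\emph{Step 2: local conditions.} Let $w$ be $\pp$ or $\pb$, and let $\RR_w$ be the image of $\widehat\TT[\GG_w]$ in $\RR$. For $j\leq d$, the character $\epsilon^j$ occurs exactly once in the residual representation restricted to $\GG_w$, since $\nu_0$ is not exceptional. Lifting idempotents gives orthogonal idempotents $\varepsilon_1,\ldots,\varepsilon_d\in\RR_w$ that pick out these characters. Each $\varepsilon_j$ has trace $1$. It therefore acts as $1$ on the graded piece $\kappa_j$ (or $\kappa'_j$) of $R_\qq$, and as $0$ on all the other constituents.

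At $\pp$, the character $\kappa_1$ is a quotient of $R_\qq$, so $\varepsilon_1\RR_\pp(1-\varepsilon_1)=0$. Thus $(1-\varepsilon_1)\mathcal E$ is a $\GG_\pp$-stable complement to $\epsilon$. All the extensions in \eqref{ext} therefore split at $\pp$.

At $\pb$, for $2\leq j\leq d$, the image of $\varepsilon_j$ lies in the subrepresentation with graded pieces $\kappa'_j,\ldots,\kappa'_d$, which $\varepsilon_1$ kills. So $\varepsilon_1\RR_\pb\varepsilon_j=0$. For these $j$ the extensions also split at $\pb$.

\emph{Step 3: the lengths of the $N_j$.} Let $2\leq j\leq d$. For $w\nmid p$ we have $H^1(E_w,k(1-j))=0$. By Step 2, $\Hom(N_j,k)$ consists of classes in $H^1(\GG,k(1-j))$ that are everywhere locally trivial. By Poitou--Tate duality, such classes are dual to a subspace of $H^2(\GG,k(j))$, which is zero by Soul\'e's theorem \cite{So}. Hence $N_j=0$.

For $j>d$, the sum of the maps \eqref{ext} lands in the classes of $T_0\otimes A/\varpi^a$ that are trivial at $\pp$. The dimension of this space is at most the corank of $\Sel(D[\varpi^a])$. The kernel of $\Sel(D[\varpi^a])\to\Sel(D)[\varpi^a]$ lies in $H^0(\GG,D)/\varpi^a$. This is finite, because $(\rho\nu_0)^\vee(1)$ has no invariants. So the dimension is at most that of $X\otimes_\Lambda A/\varpi^a$. Letting $a\to\infty$ gives
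\begin{equation}\label{length}
\sum_{j\neq1}\mathrm{length}_A\,N_j\leq\ord_{\nu_0}f_X.
\end{equation}

\emph{Step 4: the element $t$.} Write $N_j=\bigoplus_\alpha A/\varpi^{m_{j\alpha}}$, and lift the generators to $b_{j\alpha}\in B_{1j}$. Apply Nakayama's lemma to $\bigoplus_{j\neq1}B_{1j}$, as a right module over the matrix ring $(B_{lj})_{l,j\neq1}$. It gives $B_{1j}=\sum_{l,\beta}b_{l\beta}B_{lj}$. Hence there are relations
$$\varpi^{m_{j\alpha}}b_{j\alpha}=\sum_{l,\beta}b_{l\beta}\,C_{l\beta,j\alpha},$$
with $C_{l\beta,j\alpha}\in B_{lj}$, and $C_{l\beta,j\alpha}\in I$ when $l=j$. Put
$$t=\det\big(\diag(\varpi^{m_{j\alpha}})-C\big),$$
with $t=1$ if there are no generators. Every product of entries of $C$ along a cycle lies in $I$. So $t\in\widehat\TT$, and $\lambda(t)=\varpi^{\sum m_{j\alpha}}$. By \eqref{length}, the order of $\lambda(t)$ is at most $\ord_{\nu_0}f_X$. By Cramer's rule $tb_{j\alpha}=0$, so $tB_{1j}=0$ for all $j\neq1$.

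Let $\qq$ be a minimal prime of $\widehat\TT$ not containing $t$. All the $B_{1j}$ with $j\neq1$ vanish on its component. So the $(1,1)$ entry is a character $\kappa:\GG\to(\widehat\TT/\qq)^\times$, a constituent of $R_\qq$ that reduces to $\epsilon$. By Step 2 it equals $\kappa_1$ on $\GG_\pp$ and $\kappa'_1$ on $\GG_\pb$. Thus $\kappa\epsilon^{-1}$ is unramified above $p$. Modulo any power of the maximal ideal, its logarithm is a continuous homomorphism to a $k$-vector space, unramified above $p$, and hence zero. So $\kappa=\epsilon$, and $\qq\supset\mathfrak a$.

Every minimal prime of the reduced ring $\widehat\TT$ thus contains $t$ or $\mathfrak a$, so $t\mathfrak a=0$. Extend $t$ by zero on the other local factors of $\TT\otimes_\Lambda A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\nu_0$ be non-exceptional. We may assume that $f_X\neq0$. Put $M'=M\otimes_\Lambda A'$. By Proposition \ref{nonvan}, $\theta(\VV\otimes A')$ is a direct summand of $M'$ of rank $\dim\VV$. By \eqref{efix} it is contained in $e(M^\theta\otimes A')$. So Proposition \ref{rank} shows that
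$$e(M^\theta\otimes A')=\theta(\VV\otimes A').$$
By Proposition \ref{nonvan} again, there is $F\in M'$ with $\theta^*(F)=1$. Take $t$ as in Proposition \ref{ribet}. Then $tF$ is killed by $\mathfrak a$, so $etF=\theta(\phi)$ for some $\phi\in\VV\otimes A'$. By \eqref{efix} and Proposition \ref{norm},
$$\lambda(t)=\theta^*(etF)=\theta^*(\theta(\phi))=c\,\LL\cdot\langle\phi,\phi'\rangle.$$
Therefore $\ord_{\nu_0}\LL\leq\ord_{\nu_0}\lambda(t)\leq\ord_{\nu_0}f_X$.
\end{proof}

\begin{remar}
The last identity is the congruence theorem. Any Hecke operator that kills all the families not containing $\epsilon$ has an eigenvalue on the lift of $\pi$ that is divisible by $\LL$ at $\nu_0$. In particular, at each zero of $\LL$, exceptional or not, the lift of $\pi$ meets a family whose Galois representation does not contain $\epsilon$.
\end{remar}

\section{Other values of $s$}
Now let $\Pi=\BC(\pi)\otimes\xi$ be cuspidal and unramified at $\pp$, with $\xi|_{\A^\times}=\eta^n$. Put $\rho=r(\Pi,1/2)$. Let $\Gamma_2$ be the Galois group of the $\Z_p^2$-extension of $E$. Define $X_2$, and its characteristic series $f_2\in\OO[[\Gamma_2]]$, as in \S\ref{statement} with $\Gamma_2$ in place of $\Gamma$.

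For $z\in\Z_p$, the \emph{line} $z$ is the set of characters $\langle\epsilon\rangle^z\nu$, where $\nu$ is a character of $\Gamma$ and $\langle\epsilon\rangle$ is the pro-$p$ part of $\epsilon$. The line $0$ is the central one.

Let $j>n$ be a multiple of $p-1$. Let $\beta$ be a character of $\Gamma$ that comes from an everywhere unramified Hecke character of infinity type $(z/\overline z)^b$, with $b$ large. Such $\beta$ exist. Theorem \ref{main} applies to $\Pi\otimes\beta$ at $s=j+1/2$, with no exceptional characters. We assume the following interpolation property.

\begin{itemize}
\item[(I)] There is $\LL_2\in\OO_{\C_p}[[\Gamma_2]]$ such that, for all large $j$ as above and some $\beta$ for each, the function $\nu\mapsto\LL_2(\epsilon^j\beta\nu)$ is a unit of $\Lambda'$ times the function $\LL$ attached to $(\Pi\otimes\beta,\,j+1/2)$.
\end{itemize}
This is the expected shape of the two-variable $p$-adic $L$-function. Formulas of this shape are proved, under various conditions on $\pi$, in \cite{EW,EHLS,Ma}. We have not reconciled their normalisations with ours, so we keep (I) as a hypothesis.

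\begin{cor}\label{two}
Assume \emph{(I)}.
\begin{enumerate}
\item On every line on which $\LL_2$ is not identically zero, $\LL_2$ divides $f_2$ in $\Lambda'$.
\item If the restriction of $\LL_2$ to the central line has a unit coefficient, then $\LL_2$ divides $f_2$ in $\OO_{\C_p}[[\Gamma_2]]$.
\end{enumerate}
\end{cor}
\begin{proof}
We may assume that $f_2\neq0$. After inverting $p$, pseudo-null modules are supported at finitely many points. So for all but finitely many lines, the restriction of $f_2$ is the characteristic series of the restriction of $X_2$, up to a unit of $\Lambda'$.

On the line $j$, the kernel of the map from the one-variable Selmer group to the two-variable one is controlled by $H^0(\GG,\cdot)$, as in Step 3 above. It contributes nothing at non-exceptional characters. So by Theorem \ref{main}, $\LL_2$ divides $f_2$ on the line $j$, for all large multiples $j$ of $p-1$. These $j$ are dense in $\Z_p$.

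For (1), we may assume that $f_2$ is non-zero on the line $z$. Take a point of that line, and a closed disc around it containing no other zero of $\LL_2$ or $f_2$. For $j$ close enough to $z$, each function has the same number of zeros in the disc on the line $j$ as on the line $z$. So the order of $\LL_2$ at the point is at most that of $f_2$.

For (2), let the first unit coefficient be that of $Y^l$. Weierstrass division gives $f_2=q\LL_2+r$, with $r$ a polynomial in $Y$ of degree less than $l$. On each line $j$ as above, $\LL_2$ has $l$ zeros, counted with multiplicity, and they are zeros of $r$. So $r$ vanishes on infinitely many of these lines, and $r=0$.
\end{proof}

\end{document}
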